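\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[T1]{fontenc}
\usepackage[centering]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Cu}{\operatorname{Cu}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\title[Densest subgraphs and crossed products]{Densest subgraphs and regularity of crossed products by non-amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the reduced crossed products of minimal Cantor actions of arbitrary countable non-amenable groups. We prove that if the action is essentially free and has dynamical comparison, or factors onto such an action, then the crossed product has strict comparison and real rank zero, and is either purely infinite or of stable rank one. The group need not be exact or $C^\ast$-simple, nor contain free subgroups. We deduce that every countable non-amenable group has a free minimal Cantor action whose crossed product has strict comparison, real rank zero and stable rank one. The main tool is a substitute for F\o lner tilings, built from finite subgraphs of a Cayley graph of nearly maximal density. We also show that the topological full group of a minimal Cantor action is either amenable or $C^\ast$-simple, which answers a question of Le Boudec and Matte Bon.
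\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group acting minimally on a compact space $X$. Simplicity of the associated reduced $C^\ast$-algebras can be read off from the dynamics. The crossed product $C(X)\rtimes_r G$ is simple if the action is topologically free \cite{AS}, and $C^\ast_r(G)$ is simple exactly when $G$ has a topologically free boundary \cite{KK}. Through the latter criterion, Le Boudec and Matte Bon \cite{LBMB} obtained $C^\ast$-simplicity for many groups of homeomorphisms, including groups without free subgroups.

Once an algebra is known to be simple, one asks how closely it resembles a von Neumann factor. The central property is \textbf{strict comparison}, which says that positive elements are compared by their traces. Two others are \textbf{stable rank one} and \textbf{real rank zero}: the invertible elements are dense in the algebra, respectively in its self-adjoint part.

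For free minimal actions of amenable groups on the Cantor set, all three properties hold. The proof combines F\o lner tilings with \textbf{comparison}, the property that a clopen set can be cut up and moved into another one as soon as it is smaller for all invariant measures \cite{Ke,KS,ABBL}. Glasner and Liu showed that comparison is automatic in this setting \cite{GL}.

A non-amenable group has no F\o lner sets, and results for its measure preserving actions have relied on special features of the group. Bell, Geffen and Kerr obtained stable rank one for generic actions of free groups in two natural classes \cite{BGK}. The closest result to ours is due to Bell \cite{Be}. It says that if $G$ has Ozawa's property PHP \cite{Oz}, then every minimal, uniquely ergodic Cantor action with comparison has a completely selfless crossed product, which therefore has the three properties. Property PHP is a ping-pong condition. It implies $C^\ast$-simplicity, and holds for the $C^\ast$-simple groups that are linear or acylindrically hyperbolic.

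\subsection{From comparison to strict comparison}

Our main result applies to every non-amenable group, and allows any number of invariant measures. An action is \textbf{essentially free} if the fixed point set of each non-trivial element is nowhere dense and is null for every invariant probability measure.

\begin{thm}\label{T:main}
Let $G$ be a countable non-amenable group acting minimally on the Cantor set $X$. Assume that the action factors onto an essentially free Cantor action with comparison. Then $C(X)\rtimes_r G$ is simple, and has strict comparison and real rank zero. Moreover:
\begin{enumerate}[label=(\roman*)]
\item if $X$ has no invariant probability measure, it is purely infinite;
\item if $X$ has an invariant probability measure, it has stable rank one;
\item if $X$ has exactly one invariant probability measure, it is selfless.
\end{enumerate}
\end{thm}

Together with the amenable case, this shows that comparison implies strict comparison for the free minimal Cantor actions of all countable groups. Bell's theorem is not entirely contained in ours, as it needs no freeness and gives complete selflessness.

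Comparison is only required of a factor. For instance, the theorem covers every minimal Cantor extension of a free odometer of a non-amenable residually finite group. For Thompson's groups $T$ and $V$, essential freeness holds for every minimal Cantor action that does not factor onto the standard action, by \cite[Theorem 1.8]{LBMB} and \cite{DM}.

\subsection{Actions without comparison}

Comparison can fail for minimal actions of non-amenable groups \cite{BP}. Without it, our method still reduces strict comparison to a question about clopen sets. Here $\precsim$ is Cuntz subequivalence and $d_\mu$ is the rank function of an invariant measure $\mu$; see \S\ref{S:cuntz}.

\begin{thm}\label{T:reduction}
Let $G$ be a countable non-amenable group acting essentially freely on the Cantor set $X$, with an invariant probability measure. Let $a,b\in M_n(C(X)\rtimes_r G)$ be positive elements with $d_\mu(a)<d_\mu(b)$ for every invariant probability measure $\mu$. Then for every $\delta>0$ there are projections $p,q\in M_n(C(X))$ such that
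\[(a-\delta)_+\precsim p,\qquad q\precsim b,\qquad d_\mu(p)<d_\mu(q)\ \text{ for all }\mu.\]
\end{thm}

\subsection{Existence of regular actions}

Comparison can always be achieved by passing to an extension, without losing any invariant measure.

\begin{thm}\label{T:extension}
Every free minimal Cantor action of a countable group has a minimal Cantor extension with comparison, to which every invariant probability measure lifts.
\end{thm}

Elek proved that every countably infinite group has a free minimal Cantor action with an invariant probability measure \cite{El}. Theorems \ref{T:main} and \ref{T:extension} therefore give the following, which was known for amenable groups.

\begin{cor}\label{C:all}
Every countable non-amenable group $G$ has a free minimal action on the Cantor set $X$ such that $C(X)\rtimes_r G$ has strict comparison, real rank zero and stable rank one.
\end{cor}

\subsection{$C^\ast$-simplicity for topological full groups}

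Le Boudec and Matte Bon proved that the topological full group of a free minimal Cantor action of a non-amenable group is $C^\ast$-simple. They asked whether faithfulness can replace freeness \cite[\S 4.5]{LBMB}. Brix and Scarparo treated topologically free actions \cite{BS}. Scarparo then showed that the full group is $C^\ast$-simple if and only if its alternating subgroup is non-amenable \cite{Sc}. A short argument based on \cite{Sc} and \cite{GL} gives the complete answer.

\begin{thm}\label{T:full}
The topological full group of a minimal Cantor action of a countable group is either amenable or $C^\ast$-simple. In particular it is $C^\ast$-simple if the acting group is non-amenable and acts faithfully.
\end{thm}

\subsection{The method and its limits}

The tiles of a F\o lner tiling can be disconnected from each other by deleting their boundaries, which are small. We show that every non-amenable group has tilings that can also be disconnected by deleting a small proportion of each tile. The tiles are built from translates of a finite set of nearly maximal edge density. Too many edges between finitely many translates would produce a denser set, so Hall's theorem lets us share these edges out evenly.

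The deleted set is not determined by any local rule, so it is invisible in the crossed product. We therefore choose in each tile a random subspace that works for all small deleted sets at once.

Two problems remain open. We do not know whether comparison can be dropped from Theorem \ref{T:main}. Nor do we settle whether $C^\ast_r(G)$ has strict comparison for every $C^\ast$-simple group (see \cite[Problem XCI]{STW}), since our tiles come from clopen subsets of $X$.

\subsection*{Organization}

Section \ref{S:prelim} fixes notation and contains two elementary lemmas. The tilings are constructed in Section \ref{S:castles}. Section \ref{S:comparison} uses them to prove Theorems \ref{T:main} and \ref{T:reduction}. Theorems \ref{T:extension} and \ref{T:full} are proved in Section \ref{S:appl}, which depends only on Section \ref{S:prelim}.

\section{Preliminaries}\label{S:prelim}

\subsection{Notation and terminology}

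Throughout, $G$ is a countable group acting on the Cantor set $X$, and $(s\cdot f)(x)=f(s^{-1}x)$ for $f\in C(X)$. The compact set of invariant probability measures is denoted $M_G(X)$. It may be empty.

For clopen sets $U,U'$ we write $U\prec U'$ if there are a finite clopen partition $U=\bigsqcup U_j$ and elements $g_j\in G$ such that the $g_jU_j$ are disjoint subsets of $U'$. The action has \textbf{comparison} if $U\prec U'$ whenever $U'\neq\varnothing$ and $\mu(U)<\mu(U')$ for all $\mu\in M_G(X)$.

\subsection{Crossed products}\label{S:cuntz}

Let $\A=C(X)\rtimes_r G$, with canonical unitaries $u_g$ and conditional expectation $E\colon\A\to C(X)$. For $x\in X$, let $\pi_x$ be the representation on $\ell^2(G)$ given by
\[\pi_x(f)\delta_h=f(hx)\delta_h,\qquad \pi_x(u_g)\delta_h=\delta_{gh}.\]
The sum of the $\pi_x$ is faithful, and the right translation $\delta_h\mapsto\delta_{hg}$ conjugates $\pi_{gx}$ to $\pi_x$. We keep the same notation for the representations of $M_n(\A)$ on $\ell^2(G)\otimes\C^n$. For $T\subset G$, we write $1_T$ for the projection onto $\ell^2(T)\otimes\C^n$.

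For $c\in M_n(\A)$ and $\mu\in M_G(X)$, put
\[\rho(c)=\sum_{j=1}^n E(c_{jj})\in C(X),\qquad \tau_\mu(c)=\int\rho(c)\,d\mu .\]
Let $f_\delta(t)=\min(t/\delta,1)$. For $a\geq0$, the number $d_\mu(a)$ is the increasing limit of $\tau_\mu(f_\delta(a))$ as $\delta\to0$.

For positive matrices $a,b$ over $\A$, we write $a\precsim b$ if $a$ is a limit of elements $zbz^\ast$. This holds if and only if $(a-\delta)_+\precsim b$ for all $\delta>0$. When the action is essentially free, the $\tau_\mu$ are all the tracial states of $\A$. Then $\A$ has \textbf{strict comparison} if $a\precsim b$ whenever
\begin{equation}\label{E:ranks}
b\neq0\quad\text{and}\quad d_\mu(a)<d_\mu(b)\ \text{ for all }\mu\in M_G(X).
\end{equation}
By compactness of $M_G(X)$, \eqref{E:ranks} implies that for each $\delta>0$ there is $\delta'>0$ with
\begin{equation}\label{E:traces}
\tau_\mu(f_\delta(a))<\tau_\mu(f_{\delta'}(b))\ \text{ for all }\mu\in M_G(X).
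\end{equation}

\subsection{Castles}\label{S:castledef}

A \textbf{castle} is a finite family $(V_i,S_i)$ of non-empty clopen sets $V_i$, the \textbf{bases}, and non-empty finite sets $S_i\subset G$, the \textbf{shapes}, such that the levels $sV_i$, $s\in S_i$, are pairwise disjoint. The union of the levels is the \textbf{footprint}, and $\min|S_i|$ is the \textbf{height}. The \textbf{tiles} at $x\in X$ are the sets $S_ig$ with $gx\in V_i$. They partition the set of $h\in G$ for which $hx$ is in the footprint. Subdividing the bases does not change the tiles.

For each $i$, the elements $u_s1_{V_i}u_t^\ast$, $s,t\in S_i$, are matrix units. So a family of projections $P_i$ on $\ell^2(S_i)\otimes\C^n$ defines a projection in $M_n(\A)$. Under $\pi_x$ it acts as $P_i$ on every tile $S_ig$, and as zero off the tiles. It is equivalent to a projection in $M_n(C(X))$, and to the direct sum over $i$ of $\rk P_i$ copies of $1_{V_i}$.

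Suppose that a set $W$ disjoint from the footprint is a finite disjoint union $\bigsqcup g_kW_k$, where each $W_k$ is a clopen subset of a base. We can then \textbf{attach} $W$ to the castle, by subdividing the bases along the $W_k$ and adding $g_k$ to the shapes over $W_k$.

\begin{lemma}\label{L:towers}
If the action is minimal, every non-empty clopen set $C$ is the footprint of castles of arbitrarily large height.
\end{lemma}

\begin{proof}
Every orbit meets $C$ in an infinite set, so $C$ contains arbitrarily many disjoint translates of a small enough clopen set $V$. Finitely many translates of $V$ cover the rest of $C$, which can thus be attached.
\end{proof}

\subsection{Transport of functions}

A \textbf{transport} of $f\in C(X)_+$ is a function $\sum_s s\cdot(h_sf)$, where $(h_s)_{s\in G}$ is a finitely supported partition of unity in $C(X)_+$.

\begin{lemma}\label{L:transport}
Assume that the action is minimal. Let $f,g\in C(X)_+$ satisfy $g\neq0$ and $\mu(f)<\mu(g)$ for all $\mu\in M_G(X)$. Then $f$ and $g$ have transports $f'$ and $g'$ with $f'<g'$ everywhere.
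\end{lemma}

\begin{proof}
The transports of a function form a convex set. If the conclusion fails, the Hahn--Banach theorem gives a probability measure $\nu$ with $\nu(g')\leq\nu(f')$ for all transports $f',g'$. Let $\nu_0$ be the infimum of the translates of $\nu$ in the lattice of measures. It is invariant, and $\nu_0(f)=\inf_{f'}\nu(f')$. By minimality some translate of $g$ has positive $\nu$-integral, so $\nu_0(f)>0$. Also $\nu_0(g)\leq\nu(g)\leq\nu_0(f)$. Normalizing $\nu_0$ gives a contradiction.
\end{proof}

\section{Separated castles}\label{S:castles}

\begin{defin}\label{D:sep}
Let $F\subset G$ be finite and $\eps>0$. A castle is \textbf{$(F,\eps)$-separated} if the following holds for every $x\in X$ and every finite family $\mathcal T$ of tiles at $x$. There are sets $A_T\subset T$ with $|A_T|\leq\eps|T|$ such that
\[F(T\setminus A_T)\cap(T'\setminus A_{T'})=\varnothing\quad\text{for all distinct }T,T'\in\mathcal T.\]
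\end{defin}

A castle with F\o lner shapes is separated, with $A_T$ the boundary of $T$. In general $A_T$ may depend on the whole family $\mathcal T$.

\subsection{Densest sets}

Let $D\subset G$ be finite. A \textbf{$D$-edge} is a pair $(z,z')\in G^2$ with $z'\in Dz$. Let $e(Z)$ be the number of $D$-edges with both ends in the finite set $Z$, and put
\[e^\ast=\sup_{Z\neq\varnothing}\frac{e(Z)}{|Z|}\leq|D|.\]
A non-empty finite set $Y$ is \textbf{$(D,\eta)$-dense} if $e(Y)\geq(e^\ast-\eta)|Y|$. A disjoint union of right translates of such a set is again $(D,\eta)$-dense. So there are arbitrarily large ones when $G$ is infinite.

Given $Y$ and a set $\omega\subset G$, we call the sets $Yg$, $g\in\omega$, \textbf{blocks}. A point $z$ is \textbf{private} if there is exactly one $g\in\omega$ with $z\in Yg$. Let $Y_g$ be the set of private points of $Yg$.

\begin{lemma}\label{L:dense}
Let $Y$ be $(D,\eta)$-dense, let $\omega\subset G$, and let $\omega_0\subset\omega$ be finite. There are sets $R_g\subset Y_g$, $g\in\omega_0$, with $|R_g|\leq\lceil\eta|Y|\rceil$, such that no $D$-edge joins $Y_g\setminus R_g$ to $Y_{g'}\setminus R_{g'}$ for distinct $g,g'\in\omega_0$.
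\end{lemma}

\begin{proof}
Call an edge \emph{crossing} if it joins $Y_g$ to $Y_{g'}$ for distinct $g,g'\in\omega_0$. Let $\omega_1\subset\omega_0$, and let $m$ be the number of crossing edges with $g,g'\in\omega_1$. Let $Z_k$ be the set of points that lie in $Yg$ for at least $k$ elements $g\in\omega_1$. An edge contained in $k$ of these blocks is contained in each of $Z_1,\dots,Z_k$. The $m$ crossing edges are contained in $Z_1$, and in no block. Hence
\[m+|\omega_1|\,e(Y)\leq\sum_{k\geq1}e(Z_k)\leq e^\ast\sum_{k\geq1}|Z_k|=e^\ast|\omega_1||Y|,\]
so $m\leq\eta|Y||\omega_1|$.

By Hall's theorem, we can therefore assign each crossing edge to one of the two blocks containing its ends, so that no block receives more than $\lceil\eta|Y|\rceil$ edges. (This is Hakimi's orientation argument \cite{Ha}.) Let $R_g$ consist of the ends in $Y_g$ of the edges assigned to $Yg$.
\end{proof}

\subsection{Choosing the blocks}

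We will first choose $\omega$ at random, and then replace the random set by a clopen rule. The next lemma does this by the method of conditional expectations. For a clopen set $V$, write $\omega_x=\{g\in G: gx\in V\}$, so that $\omega_{hx}=\omega_xh^{-1}$.

\begin{lemma}\label{L:derandom}
Assume that the action is essentially free. Let $\varphi(\omega)\geq0$ be a function of $\omega\subset G$ that depends only on $\omega\cap J$, with $J$ finite. Let $\Ex\varphi$ be its mean when the elements of $G$ are put in $\omega$ independently with probability $p$. Then for every $\eps>0$ there is a clopen set $V$ such that
\[\int\varphi(\omega_x)\,d\mu(x)\leq\Ex\varphi+\eps\quad\text{for all }\mu\in M_G(X).\]
\end{lemma}

\begin{proof}
The points fixed by some element of $JJ^{-1}\setminus\{1\}$ form a closed set that is null for every $\mu\in M_G(X)$. By Dini's theorem it has a clopen neighbourhood $U$ with $\|\varphi\|_\infty|J|\mu(U)\leq\eps$ for all $\mu$. Partition $X\setminus U$ into clopen sets $X_1,\dots,X_m$ such that, for each $j$, the sets $g^{-1}X_j$, $g\in J$, are disjoint. We put $V\cap U=\varnothing$ and define the sets $V\cap X_j$ in turn.

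Once $V$ is defined on $X_1\cup\dots\cup X_j$, let $\varphi_j(x)$ be the mean of $\varphi(\omega)$ conditioned on
\[1_\omega(g)=1_V(gx)\quad\text{for all }g\in J\text{ with }gx\in X_1\cup\dots\cup X_j.\]
Thus $\varphi_0=\Ex\varphi$, and $\varphi_m(x)=\varphi(\omega_x)$ unless $Jx$ meets $U$.

Suppose that $\varphi_{j-1}$ is defined. For $y\in X_j$, $g\in J$ and $t\in\{0,1\}$, let $\psi_{g,t}(y)$ be the mean that defines $\varphi_{j-1}(g^{-1}y)$, further conditioned on $1_\omega(g)=t$. These functions are locally constant, and
\[\varphi_{j-1}(g^{-1}y)=p\,\psi_{g,1}(y)+(1-p)\,\psi_{g,0}(y).\]
Let $1_V(y)=t(y)$ be the least $t$ that minimizes $\sum_{g\in J}\psi_{g,t}(y)$. We have $\varphi_j=\varphi_{j-1}$ off the disjoint sets $g^{-1}X_j$. So for every invariant $\mu$,
\[\int(\varphi_j-\varphi_{j-1})\,d\mu=\int_{X_j}\sum_{g\in J}\big(\psi_{g,t(y)}(y)-\varphi_{j-1}(g^{-1}y)\big)\,d\mu(y)\leq0.\]
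Hence $\int\varphi_m\,d\mu\leq\Ex\varphi$, and the lemma follows from the choice of $U$.
\end{proof}

\subsection{Construction of separated castles}

Private points fill only a fixed proportion of the group. Non-amenability allows us to reach almost all other points from them with a set of translations that does not depend on $Y$.

\begin{prop}\label{P:castle}
Let $G$ be non-amenable and the action essentially free. For every finite $F\subset G$, $\eps\in(0,1)$ and $n\geq1$, there is a non-empty $(F,\eps)$-separated castle of height at least $n$ whose footprint has measure at least $1-\eps$ for all $\mu\in M_G(X)$.
\end{prop}

\begin{proof}
Let $\theta^2=\eps/10$. By Kesten's criterion there is a finitely supported probability measure $\nu$ on $G$ with $\|\lambda(\nu)\|\leq\theta$, where $\lambda$ is the left regular representation. Let $K=\operatorname{supp}\nu\cup\{1\}$, ordered so that $1$ comes first. Put
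\[D=K^{-1}FK,\qquad\eta=\frac{\eps\theta^2}{2|K|}.\]
Choose a $(D,\eta)$-dense set $Y$ with $|Y|\geq\max(1/\eta,\,n/\theta^2)$. Say that $\omega\subset G$ is \emph{covering} if $k^{-1}$ is private for some $k\in K$.

\smallskip
\emph{Step 1: a random $\omega$.} Put each element of $G$ in $\omega$ independently with probability $1/|Y|$. Let $I_k$ be the indicator of the event that $k^{-1}$ is private, that is, $|\omega\cap(kY)^{-1}|=1$. Its mean is $(1-1/|Y|)^{|Y|-1}\geq\exp(-1)$.

Let $B=(kY\cap k'Y)^{-1}$. Given $\omega\cap B$, the variables $I_k$ and $I_{k'}$ are independent. Their conditional means take values in $[0,1]$ and are constant on the event $\omega\cap B=\varnothing$, whose complement has probability at most $|B|/|Y|$. So these means have variance at most $|B|/|Y|$, and $\operatorname{Cov}(I_k,I_{k'})\leq|kY\cap k'Y|/|Y|$. It follows that
\[\operatorname{Var}\Big(\sum_k\nu(k)I_k\Big)\leq\frac{\|\lambda(\nu)1_Y\|^2}{|Y|}\leq\theta^2.\]
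By Chebyshev's inequality, $\omega$ fails to be covering with probability at most $8\theta^2$.

Apply Lemma \ref{L:derandom} to $\varphi(\omega)=1_{\{\omega\text{ is not covering}\}}+\theta^2|Y|\,1_\omega(1)$, whose mean is at most $9\theta^2$. We obtain a clopen set $V$ such that the clopen set $C=\{x:\omega_x\text{ is covering}\}$ satisfies
\begin{equation}\label{E:cost}
\mu(X\setminus C)+\theta^2|Y|\,\mu(V)\leq\eps\quad\text{for all }\mu\in M_G(X).
\end{equation}
If $M_G(X)$ is empty this says nothing. In that case we take for $V$ a non-empty clopen set whose translates $yV$, $y\in Y$, are disjoint.

\smallskip
\emph{Step 2: the castle.} For $x\in C$, let $k\in K$ be the first element such that $k^{-1}$ is private for $\omega_x$. There is a unique $y\in Y$ with $(ky)^{-1}x\in V$. Put $\sigma(x)=ky$. For $v\in V$ let
\[S(v)=\{s\in KY: sv\in C,\ \sigma(sv)=s\}.\]
The maps $\sigma$ and $S$ are locally constant. Every $x\in C$ is uniquely of the form $sv$ with $v\in V$ and $s\in S(v)$. So partitioning $V$ according to the value of $S$ gives a castle with footprint $C$.

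Discard the bases on which $|S(v)|<\theta^2|Y|$. The remaining castle has height at least $n$, and by \eqref{E:cost} its footprint has measure at least $1-\eps$. It is non-empty also when $M_G(X)=\varnothing$, because then all points of all blocks are private and $S(v)\supset Y$.

\smallskip
\emph{Step 3: separation.} Fix $x\in X$, and consider the blocks of $\omega_x$. Each tile at $x$ has the form $T_g=S(gx)g$ with $g\in\omega_x$. We claim that $T_g\subset KY_g$. Indeed, let $h=sg\in T_g$, and write $s=\sigma(hx)=ky$ as above. Since $k^{-1}$ is private for $\omega_{hx}=\omega_xh^{-1}$, the point $k^{-1}h=yg$ is private for $\omega_x$.

Given finitely many tiles $T_g$, take the sets $R_g$ of Lemma \ref{L:dense} and put $A_{T_g}=T_g\cap KR_g$. Then
\[|A_{T_g}|\leq2|K|\eta|Y|=\eps\theta^2|Y|\leq\eps|T_g|,\qquad T_g\setminus A_{T_g}\subset K(Y_g\setminus R_g).\]
An $F$-edge between $T_g\setminus A_{T_g}$ and $T_{g'}\setminus A_{T_{g'}}$ with $g\neq g'$ would thus give a $D$-edge between $Y_g\setminus R_g$ and $Y_{g'}\setminus R_{g'}$. There is none.
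\end{proof}

Comparison absorbs the remainder, as it does for amenable groups \cite{KS}. This is its only use in the proof of Theorem \ref{T:main}.

\begin{cor}\label{C:castle}
If the action in Proposition \ref{P:castle} has comparison, the castle can be chosen with footprint $X$.
\end{cor}

\begin{proof}
Apply the proposition with $\eps/8$ and with height at least $\max(n,2/\eps)$. Let $W$ be the complement of the footprint. Choose $S_i'\subset S_i$ with $\eps|S_i|/4\leq|S_i'|\leq\eps|S_i|/2$. For every invariant $\mu$,
\[\mu(W)\leq\frac\eps8<\frac\eps4\Big(1-\frac\eps8\Big)\leq\mu\Big(\bigcup_iS_i'V_i\Big).\]
So $W\prec\bigcup_iS_i'V_i$. This lets us attach $W$ while adding at most $|S_i'|$ elements to each shape over $V_i$. Adding the new points of each tile $T$ to $A_T$ shows that the resulting castle is $(F,\eps)$-separated.
\end{proof}

\section{From separated castles to strict comparison}\label{S:comparison}

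\subsection{Random subspaces}

Over the reals, the next lemma is a case of Gordon's escape theorem \cite{Go}. We need it over $\C$, with constant close to $1$. The proof uses the barrier method of \cite{BSS}, in the random form developed in \cite{SV,CT}.

\begin{lemma}\label{L:subspace}
Let $0<\theta\leq1/100$. Let $M$ be a positive invertible operator on a finite-dimensional complex Hilbert space $H$, and let $r$ be an integer with $4\theta^{-9}\leq r\leq\dim H$. Let $L$ be a uniformly random subspace of codimension $r$. With probability at least $1-\exp(-2\theta^4r)$,
\[\langle M^{-1}u,u\rangle\geq(1-7\theta)\frac{r}{\Tr M}\|u\|^2\quad\text{for all }u\in L.\]
\end{lemma}

\begin{proof}
We may assume $\Tr M=1$. Put $L_0=H$ and $L_{j+1}=L_j\cap g_j^\perp$, where $g_j$ is a standard complex Gaussian vector in $L_j$. Then $L_r$ has the law of $L$. Let $H_j$ be the compression of $M^{-1}$ to $L_j$. Starting from $\ell_0=0$, we define numbers $\ell_j$ such that
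\[H_j-\ell_j\text{ is positive definite}\quad\text{and}\quad\Phi_j:=\Tr(H_j-\ell_j)^{-1}\text{ is non-increasing in }j.\]
Note that $\Phi_0=1$. At step $j$, write $R=(H_j-\ell_j)^{-1}$ and $g=g_j$. The inverse of $H_{j+1}-\ell_j$, extended by zero on $\C g$, is
\[R'=R-\frac{(Rg)(Rg)^\ast}{\langle Rg,g\rangle},\qquad 0\leq R'\leq R.\]

\emph{Case 1: $\|R\|>\theta^4$.} Put $\ell_{j+1}=\ell_j-\theta^{-4}$ and $\delta_j=1$. This shift lowers the top eigenvalue $t$ of $R$ by $t^2/(t+\theta^4)\geq\theta^4/2$. It also lowers the other eigenvalues, and passing to $L_{j+1}$ does not increase the trace of the inverse. So $\Phi_{j+1}\leq\Phi_j-\theta^4/2$, and this case occurs at most $2\theta^{-4}$ times.

\emph{Case 2: $\|R\|\leq\theta^4$.} Let $\alpha=\langle R^2g,g\rangle/\Tr R^2$ and $\beta=\langle Rg,g\rangle$. Put $\ell_{j+1}=\ell_j+\delta_j$, where
\[\delta_j=\frac{1-\theta}{1+\theta}\,\min(\alpha,1/\theta)\,1_{\{\beta\leq1+\theta\}}.\]
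Since $\delta_j\|R'\|\leq\theta$, the operator $H_{j+1}-\ell_{j+1}$ is positive definite, and
\[\Phi_{j+1}\leq\Tr R'+\frac{\delta_j}{1-\theta}\Tr (R')^2\leq\Tr R'+\frac\alpha\beta\Tr R^2=\Phi_j.\]
Condition on the previous steps. Then $\alpha$ is a convex combination of standard exponential variables, so $\Ex\min(\alpha,1/\theta)\geq\Ex(\alpha-\theta\alpha^2)\geq1-2\theta$. The variable $\beta$ has mean at most $1$ and variance $\Tr R^2\leq\theta^4$, so it exceeds $1+\theta$ with probability at most $\theta^2$. Thus
\[\Ex\delta_j\geq\frac{1-\theta}{1+\theta}(1-3\theta)\geq1-5\theta.\]

In both cases $\delta_j\in[0,1/\theta]$ has conditional mean at least $1-5\theta$. By the Azuma--Hoeffding inequality, $\sum_{j<r}\delta_j\geq(1-6\theta)r$ with probability at least $1-\exp(-2\theta^4r)$. On this event $\ell_r\geq(1-6\theta)r-4\theta^{-8}\geq(1-7\theta)r$.
\end{proof}

\subsection{From positive elements to projections}

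The following is the main analytic step. It holds for any action on $X$.

\begin{prop}\label{P:key}
Let $c\in M_N(\A)$ be a positive contraction, and let $\gamma\in(0,1)$. There are $F$, $\eps$ and $n$ with the following property. Let $(V_i,S_i)$ be an $(F,\eps)$-separated castle of height at least $n$. After subdividing the bases, there are projections $P_i$ on $\ell^2(S_i)\otimes\C^N$ such that
\begin{equation}\label{E:rank}
\rk P_i\leq\sum_{s\in S_i}\rho(c)(sv)+\gamma|S_i|\quad\text{for all }v\in V_i.
\end{equation}
Moreover, the projection $P\in M_N(\A)$ given by the $P_i$ on the footprint, and by the identity on its complement, satisfies:
\begin{enumerate}[label=(\roman*)]
\item $1-P\precsim1-c$;
\item $a\precsim P$ for every positive $a$ with $ca=a$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\theta=\gamma/(100N)$. Choose a contraction $d=\sum_{g\in F_0}d_gu_g$ with $\|c-d\|\leq\theta^2$, where $F_0$ is finite and symmetric and the $d_g$ are locally constant matrix functions. Put $F=F_0^2$ and $n=\lceil2\theta^{-10}\rceil$. Choose $0<\eps\leq\theta^2/8$ so small that
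\[h(\eps):=-\eps\log\eps-(1-\eps)\log(1-\eps)<4\theta^5.\]

\smallskip
\emph{Step 1: the projections.} Subdivide the bases so that the operator $M_i=1_{S_i}\pi_v(dd^\ast)1_{S_i}$ on $\ell^2(S_i)\otimes\C^N$ does not depend on $v\in V_i$. For $A\subset S_i$ with $|A|\leq\eps|S_i|$, put
\[M_{i,A}=M_i+\frac8\theta\,1_A+\theta.\]
Its trace is at most $t_i:=\Tr M_i+2\theta N|S_i|$. Let $r_i=\lceil(1+10\theta)t_i\rceil$. Since $dd^\ast\leq c+2\theta^2$, we have $t_i\leq\sum_s\rho(c)(sv)+3\theta N|S_i|\leq2N|S_i|$ for $v\in V_i$. Hence
\[2\theta|S_i|\leq r_i\leq\sum_{s\in S_i}\rho(c)(sv)+24\theta N|S_i|.\]

We claim that there is a subspace $L_i$ of codimension at most $r_i$ such that
\begin{equation}\label{E:all}
\langle M_{i,A}^{-1}u,u\rangle\geq(1+\theta)\|u\|^2\quad\text{for all }u\in L_i\text{ and all }A\text{ with }|A|\leq\eps|S_i|.
\end{equation}
If $r_i\geq N|S_i|$, take $L_i=0$. Otherwise take $L_i$ at random. We have $(1-7\theta)(1+10\theta)\geq1+\theta$, so by Lemma \ref{L:subspace} the inequality fails for a given $A$ with probability at most $\exp(-4\theta^5|S_i|)$. There are at most $\exp(h(\eps)|S_i|)$ sets $A$, which proves the claim. Let $P_i$ be the projection with kernel $L_i$. Then \eqref{E:rank} holds.

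\smallskip
\emph{Step 2: a lower bound on the kernel of $P$.} Fix $x\in X$, and omit $\pi_x$ from the notation. We show that
\begin{equation}\label{E:lower}
\|\xi-c\xi\|\geq\frac\theta2\|\xi\|\quad\text{whenever }P\xi=0.
\end{equation}
The kernel of $P$ is the direct sum of one copy of $L_i$ for each tile $S_ig$. So we may assume that $\xi=\sum_{T\in\mathcal T}\xi_T$ for a finite family $\mathcal T$ of tiles, with $\xi_T=1_T\xi$. Take sets $A_T$ as in Definition \ref{D:sep}.

The sets $F_0(T\setminus A_T)$, $T\in\mathcal T$, are pairwise disjoint. Let $\zeta_T$ be the restriction of $\xi$ to $F_0(T\setminus A_T)$. Put
\[m_T=1_Td,\qquad w_T=m_T(\xi-\zeta_T),\qquad z_T=1_T(\xi-d\xi).\]
Then $\xi_T=m_T\zeta_T+w_T+z_T$. The value of $d\xi$ at $h$ depends only on the values of $\xi$ on $F_0h$, so $w_T$ is supported in $A_T$. Since $d$ is a contraction,
\[\sum_T\|\zeta_T\|^2\leq\|\xi\|^2,\qquad\sum_T\|w_T\|^2\leq4\|\xi\|^2,\qquad\sum_T\|z_T\|^2\leq\|\xi-d\xi\|^2.\]

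Identify $T=S_ig$ with $S_i$. Then $m_Tm_T^\ast=M_i$. So the row operator
\[\Lambda=\big(m_T,\ \sqrt{8/\theta}\,1_{A_T},\ \sqrt\theta\,1_T\big)\]
satisfies $\Lambda\Lambda^\ast=M_{i,A_T}$, and it maps $(\zeta_T,\sqrt{\theta/8}\,w_T,z_T/\sqrt\theta)$ to $\xi_T$. As $\Lambda^\ast(\Lambda\Lambda^\ast)^{-1}\Lambda$ is a projection, \eqref{E:all} gives
\[(1+\theta)\|\xi_T\|^2\leq\|\zeta_T\|^2+\frac\theta8\|w_T\|^2+\frac1\theta\|z_T\|^2.\]
Summing over $T$, we obtain $\|\xi-d\xi\|^2\geq\theta^2\|\xi\|^2/2$. Since $\|c-d\|\leq\theta^2$, this proves \eqref{E:lower}.

\smallskip
\emph{Step 3: conclusion.} As $x$ was arbitrary, \eqref{E:lower} means that
\[(1-P)(1-c)^2(1-P)\geq\frac{\theta^2}4(1-P),\]
which gives (i). If $c\xi=\xi$, then
\[\frac\theta2\|(1-P)\xi\|\leq\|(1-c)(1-P)\xi\|=\|(1-c)P\xi\|\leq\|P\xi\|.\]
When $ca=a$, this applies to every $\xi$ in the range of $a$. So $a^2\leq(1+4/\theta^2)\,aPa$, which gives (ii).
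\end{proof}

\begin{proof}[Proof of Theorem \ref{T:reduction}]
Let $c_1=f_\delta(a)$ and $c_2=f_{\delta'}(b)$ be as in \eqref{E:traces}. Choose $\gamma\in(0,1)$ with $\tau_\mu(c_1)+4\gamma<\tau_\mu(c_2)$ for all $\mu$. Proposition \ref{P:castle} gives a castle to which Proposition \ref{P:key} applies for both $c_1$ and $1-c_2$, and whose footprint has measure at least $1-\gamma/n$ for all $\mu$. Let $P$ and $P'$ be the two projections obtained.

Since $c_1(a-\delta)_+=(a-\delta)_+$, we have $(a-\delta)_+\precsim P$. We also have $1-P'\precsim c_2\precsim b$. Integrating \eqref{E:rank} over the bases gives
\[\tau_\mu(P)\leq\tau_\mu(c_1)+2\gamma<\tau_\mu(c_2)-2\gamma\leq\tau_\mu(1-P').\]
By \S\ref{S:castledef}, $P$ and $1-P'$ are equivalent to projections in $M_n(C(X))$.
\end{proof}

\subsection{Proof of the main theorem}

When the castles cover $X$, the two projections can be compared tile by tile.

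\begin{thm}\label{T:general}
Assume that the action is minimal, and that for all $F$, $\eps$ and $n$ there is an $(F,\eps)$-separated castle of height at least $n$ with footprint $X$. Let $a,b$ be positive matrices over $\A$ satisfying \eqref{E:ranks}. Then for every $\delta>0$ there is a projection $P$ over $\A$ with $(a-\delta)_+\precsim P\precsim b$.
\end{thm}

\begin{proof}
Say $a,b\in M_k(\A)$. Let $c_1=f_\delta(a)$ and $c_2=f_{\delta'}(b)$ be as in \eqref{E:traces}. Note that $\rho(c_2)\neq0$, since $E$ is faithful.

Given a finite partition of unity $(h_s)$, the column $w=(u_sh_s^{1/2}\otimes1_k)_s$ is an isometry. Conjugation by $w$ preserves Cuntz classes and commutes with $f_\delta$ and $f_{\delta'}$. Moreover
\[\rho(wcw^\ast)=\sum_ss\cdot(h_s\rho(c)).\]
By Lemma \ref{L:transport}, after conjugating $a$ and $b$ by two such isometries, we may assume that $a,b\in M_N(\A)$ and that $\rho(c_1)+2\gamma\leq\rho(c_2)$ everywhere, for some $\gamma\in(0,1)$.

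Apply Proposition \ref{P:key} to $c_1$ and to $1-c_2$, with one castle whose footprint is $X$. We get projections $P$ and $P'$ with $(a-\delta)_+\precsim P$ and $1-P'\precsim b$. For $v\in V_i$, \eqref{E:rank} gives
\[\rk P_i\leq\sum_{s\in S_i}\rho(c_1)(sv)+\gamma|S_i|\leq\sum_{s\in S_i}\rho(c_2)(sv)-\gamma|S_i|\leq\rk(1-P_i').\]
Hence $P\precsim1-P'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Baire's theorem the factor has a point with trivial stabilizer. So does $X$, and the orbit of such a point is dense. Invariant measures on $X$ project to invariant measures on the factor. Hence the action on $X$ is essentially free, and $\A$ is simple \cite{AS}.

Corollary \ref{C:castle} gives separated castles covering the factor. Their preimages in $X$ have the same tiles, so Theorem \ref{T:general} applies, and $\A$ has strict comparison. If $M_G(X)=\varnothing$, then $1\precsim b$ for every non-zero positive $b$. So $\A$ is purely infinite, and has real rank zero by \cite{Zh}.

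Assume now that $M_G(X)\neq\varnothing$. The traces $\tau_\mu$ are then faithful. We claim that for every positive matrix $a$ and every $\delta>0$ there is a projection $p$ with
\begin{equation}\label{E:between}
(a-\delta)_+\precsim p\precsim a.
\end{equation}
If some point of $(0,\delta)$ is not in the spectrum of $a$, take a spectral projection. Otherwise $d_\mu((a-\delta/2)_+)<d_\mu(a)$ for all $\mu$, and Theorem \ref{T:general} applies to these two elements.

By strict comparison, the Cuntz semigroup $\Cu(\A)$ is almost unperforated. We check that it is almost divisible. By \eqref{E:between}, it suffices to find, for a non-zero projection $p$ and $k\geq1$, a projection $q$ with $k[q]\leq[p]\leq(k+1)[q]$. By Lemma \ref{L:towers}, take a castle with footprint $X$ and height at least $m$, subdivided so that $\rho(p)$ varies by at most $1/m$ on each level. Pick $v_i\in V_i$, and let $q$ be the direct sum over $i$ of
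\[\Big\lfloor\frac1{k+1/2}\sum_{s\in S_i}\rho(p)(sv_i)\Big\rfloor\]
copies of $1_{V_i}$. Then $|\tau_\mu(q)-\tau_\mu(p)/(k+1/2)|\leq2/m$ for all $\mu$. Since $\min_\mu\tau_\mu(p)>0$, strict comparison shows that $q$ works for large $m$.

A finite, separable, simple, non-elementary $C^\ast$-algebra with almost unperforated and almost divisible Cuntz semigroup has stable rank one \cite[Corollary 1.3]{Li}. This gives (ii). An algebra of stable rank one has real rank zero if every Cuntz class is the supremum of an increasing sequence of classes of projections \cite[Corollary 5]{CEI}. This holds by \eqref{E:between}. Finally, an infinite-dimensional simple unital $C^\ast$-algebra with a unique trace, and with strict comparison with respect to it, is selfless \cite[Theorem 1.1]{Ro}. This gives (iii).
\end{proof}

\section{Applications}\label{S:appl}

\subsection{Extensions with comparison}

In this subsection the action on $X$ is free and minimal. We add one subequivalence at a time, by passing to a space of matchings. To make that space minimal, we prescribe the matchings on a sequence of sparse sets, in the spirit of Marks and Unger \cite{MU}. To keep the invariant measures, we make sure that a fractional matching survives at each step.

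Let $A,B$ be clopen sets and $F\subset G$ a finite set. Consider the bipartite graph whose \emph{sources} are the points of $A$, whose \emph{targets} are the points of $B$, and in which a source $a$ is joined to the targets in $Fa$. A \textbf{fractional matching} puts non-negative weights on the edges, with total weight $1$ at each source. The total weight at a target is its \textbf{load}. A fractional matching is \textbf{strict} if all loads are less than $1$ and the weight of $(a,sa)$ is continuous in $a$ for each $s\in F$. By compactness, its loads are then at most $1-\kappa$ for some $\kappa>0$.

Assume that $B\neq\varnothing$ and $\mu(A)<\mu(B)$ for all $\mu\in M_G(X)$. Lemma \ref{L:transport} gives transports $f'=\sum_s s\cdot(h_s1_A)$ and $g'=\sum_t t\cdot(h_t'1_B)$ with $f'<g'$. Move $a\in A$ to $z=sa$ with probability $h_s(a)$, and then $z$ to $t^{-1}z$ with probability $(h_t'1_B)(t^{-1}z)/g'(z)$. The load of $b$ is $\sum_th_t'(b)f'(tb)/g'(tb)<1$. So there is a strict fractional matching for some $F$, which we now fix.

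Let $Z$ be the set of pairs $(x,m)$, where $x\in X$ and $m\colon A\cap Gx\to B$ is an injection with $m(a)\in Fa$. For $g\in G$, record the element $s\in F$ with $m(gx)=sgx$, or the symbol $\ast$ if $gx\notin A$. This makes $Z$ a closed subset of $X\times(F\cup\{\ast\})^G$, on which $G$ acts by $g(x,m)=(gx,m)$. In any closed invariant subset of $Z$, the preimages of $A$ and $B$ satisfy $A\prec B$.

A \textbf{partial solution} is an injection $\phi$ from a clopen set $A_0\subset A$ to $B$ that is locally given by elements of $F$. Its \textbf{residual graph} has sources $A\setminus A_0$ and targets $B\setminus\phi(A_0)$. We say that $\phi$ is \textbf{good} if this graph has a strict fractional matching. The empty map is good. Let $Z(\phi)$ be the closed invariant set of pairs $(x,m)\in Z$ such that $m$ agrees with $\phi$ on $A_0\cap Gx$.

\begin{lemma}\label{L:lift}
If $\phi$ is good, every $\mu\in M_G(X)$ lifts to an invariant probability measure on $Z(\phi)$.
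\end{lemma}

\begin{proof}
We use the standard augmenting path argument in the residual graph. For each $k$ this graph has a Borel matching with no augmenting path of length at most $2k+1$ \cite{EL}. Let $U_0$ be the set of unmatched sources. Let $U_j$ be the set of sources reached from $U_0$ by alternating paths of length at most $2j$, and let $N(U_j)$ be the set of their neighbours.

The fractional matching and the invariance of $\mu$ give $\mu(N(U_j))\geq\mu(U_j)$. For $j<k$ all targets in $N(U_j)$ are matched, so $\mu(U_{j+1})=\mu(U_0)+\mu(N(U_j))$. Hence $\mu(U_0)\leq1/k$.

Together with $\phi$, this matching lifts $\mu$ to an invariant measure on the compact space defined like $Z$, but with partial injections. Any weak$^\ast$ limit point as $k\to\infty$ is supported on $Z(\phi)$.
\end{proof}

\begin{lemma}\label{L:implant}
Let $\phi$ be good, and let $O\subset Z$ be an open set that meets $Z(\phi)$. There are a good extension $\phi'$ of $\phi$ and a non-empty open set $U\subset X$ such that every $(x,m)\in Z(\phi')$ with $x\in U$ lies in $O$.
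\end{lemma}

\begin{proof}
Pick $(x_0,m_0)\in O\cap Z(\phi)$. Let $c$ be a strict fractional matching of the residual graph, with loads at most $1-\kappa$. We first work in the part of this graph that lies in the orbit of $x_0$. There is a finite set $W$ of its sources such that $O$ contains every $(x,m)\in Z(\phi)$ for which $x$ is close to $x_0$ and the coordinates $g$ with $gx_0\in W$ agree with those of $(x_0,m_0)$.

\smallskip
\emph{Step 1.} Call a finite set of sources $W'\supset W$ \emph{closed} if all neighbours of $W'\setminus W$ lie in $m_0(W')$. Then $|W'\setminus W|\leq(1-\kappa)|W'|$, so $|W'|\leq|W|/\kappa$. The union of two closed sets is closed. So there is a largest closed set $W'$.

Delete $W'$ and $m_0(W')$, and call the remaining graph $\Gamma$. The map $m_0$ matches all its sources. We claim:
\begin{itemize}
\item[$(\ast)$] for every non-empty finite set $B_1$ of targets of $\Gamma$, fewer than $|B_1|$ sources of $\Gamma$ have all their $\Gamma$-neighbours in $B_1$.
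\end{itemize}
Otherwise $m_0$ would map these sources onto $B_1$, and adding them to $W'$ would give a larger closed set.

\smallskip
\emph{Step 2.} Let $\mathcal L$ be the convex set of load functions of the fractional matchings of $\Gamma$ that agree with $c$ at all but finitely many sources. It is non-empty, since the sources adjacent to $m_0(W')$ can use $m_0$. We show that some $\ell\in\mathcal L$ is less than $1$ everywhere.

Fix $\ell_0\in\mathcal L$. As $\ell_0\leq1-\kappa$ off a finite set, the functions $v$ vanishing at infinity with $\ell_0+v<1$ form a non-empty open convex subset of $c_0$. Suppose that it misses $\mathcal L-\ell_0$. The Hahn--Banach theorem then gives a non-zero summable function $w\geq0$ on the targets with $\sum_bw(b)\leq\sum_bw(b)\ell(b)$ for all $\ell\in\mathcal L$. Letting more and more sources put all their weight on a neighbour that minimizes $w$, we obtain
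\[\sum_bw(b)\leq\sum_a\min_{b\sim a}w(b).\]
Applying $(\ast)$ to the finite sets $\{w>t\}$ and integrating over $t>0$ gives the opposite strict inequality, a contradiction. So $\Gamma$ has a fractional matching $c'$ with all loads less than $1$, which agrees with $c$ off a finite set $W''$ of sources. We include in $W''$ all sources of $\Gamma$ adjacent to $m_0(W')$.

\smallskip
\emph{Step 3.} Let $\Omega\subset G$ be a finite set such that $\Omega x_0$ contains all vertices of the residual graph within distance $2$ of $W'\cup W''$. Let $U$ be a small clopen neighbourhood of $x_0$. We may assume that the sets $gU$, $g\in\Omega$, are disjoint, and that the residual graph looks the same around $\Omega x$ for all $x\in U$.

For each $x\in U$, copy the changes made at $x_0$. That is, extend $\phi$ to the points $gx$ with $gx_0\in W'$ by the same elements of $F$ as $m_0$, and give the sources $gx$ with $gx_0\in W''$ the weights that $c'$ gives to $gx_0$. This defines a partial solution $\phi'$ and a continuous fractional matching of its residual graph. The loads have changed only on the sets $gU$, $g\in\Omega$. By continuity of $c$, they are less than $1$ there if $U$ is small enough. So $\phi'$ is good, and for small $U$ it has the required property.
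\end{proof}

\begin{proof}[Proof of Theorem \ref{T:extension}]
We first treat one pair $A,B$ as above. Let $(O_k)$ be a countable basis of $Z$. Start with the empty map $\phi_0$. If $O_k$ meets $Z(\phi_{k-1})$, obtain $\phi_k$ from Lemma \ref{L:implant}. Otherwise put $\phi_k=\phi_{k-1}$. Let $X'=\bigcap_kZ(\phi_k)$.

Each $Z(\phi_k)$ is non-empty by Hall's theorem, so $X'$ is non-empty. By Lemma \ref{L:lift} and compactness, every $\mu\in M_G(X)$ lifts to $X'$. Every non-empty open subset of $X'$ contains the preimage of a non-empty open subset of $X$. Hence $X'$ is minimal. It is infinite, metrizable and zero-dimensional, so it is a Cantor set, and $A\prec B$ in $X'$.

Now iterate, to get minimal extensions $X=X_1\leftarrow X_2\leftarrow\cdots$ along which all invariant measures lift. Each $X_j$ has countably many pairs of clopen sets, and the hypothesis on a pair persists in extensions. So we can arrange that every pair in every $X_j$ that satisfies the hypothesis is treated at some stage.

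The inverse limit is a minimal Cantor action, to which the invariant measures of each $X_j$ lift. A pair of clopen sets in the limit comes from some $X_j$. If it satisfies the hypothesis in the limit, it does so in $X_j$, because all measures lift. So the limit has comparison.
\end{proof}

\subsection{Topological full groups}

Let $G$ act minimally on $X$. The \textbf{topological full group} $[[G]]$ consists of the homeomorphisms that are locally given by elements of $G$. A \textbf{$3$-cycle} is an element of order $3$ that cyclically permutes three disjoint clopen sets and is the identity elsewhere. The $3$-cycles generate a normal subgroup $\mathsf A$, Nekrashevych's alternating full group \cite{Ne}.

\begin{lemma}\label{L:abelian}
If the action has comparison and $M_G(X)\neq\varnothing$, then $[[G]]/\mathsf A$ is abelian.
\end{lemma}

\begin{proof}
All inequalities below hold for every $\mu\in M_G(X)$. Let $g\in[[G]]$ be the identity off a non-empty clopen set $C$. By Lemma \ref{L:towers}, $C$ is the footprint of a castle of height at least $6$. Taking $\lfloor|S_i|/6\rfloor$ levels over each base gives a clopen set $U\subset C$ with $\mu(C)/12\leq\mu(U)\leq\mu(C)/6$.

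The set $C\setminus(U\cup gU)$ has measure at least $4\mu(U)$. By comparison it contains two disjoint copies $U'$ and $U''$ of $U$. Compose $g$ with a $3$-cycle $gU\to U'\to U''$, and then with a $3$-cycle $U'\to U\to U''$, chosen so that the result is the identity on $U$. The result is the identity off $C\setminus U$. By iteration, every coset of $\mathsf A$ contains an element that is the identity off a clopen set of measure at most $1/5$.

Let $g$ and $g'$ be two such elements, with non-empty sets $C$ and $C'$. By comparison, $X\setminus(C\cup C')$ contains two disjoint copies of $C'$. So some $3$-cycle $t$ moves $C'$ off $C$, and $tg't^{-1}$ commutes with $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:full}]
Suppose that $[[G]]$ is not $C^\ast$-simple. Then $\mathsf A$ is amenable by \cite{Sc}.

If $g\in G$ moves $x$, then $g$ agrees near $x$ with a $3$-cycle. If $g$ fixes $x$, write $g=(gh^{-1})h$ with $hx\neq x$; then $g$ agrees near $x$ with a product of two $3$-cycles. So $\mathsf A$ and $G$ have the same orbits, the same invariant measures and the same relation $\prec$.

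By \cite{GL}, every minimal Cantor action of a countably infinite amenable group has comparison. Hence the action of $G$ has comparison and an invariant measure. By Lemma \ref{L:abelian}, $[[G]]$ is an extension of an abelian group by the amenable normal subgroup $\mathsf A$, so it is amenable. The last assertion follows because $G$ embeds in $[[G]]$ when it acts faithfully.
\end{proof}

\end{document}
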